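\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\STCONN}{\mathit{STCONN}}
\newcommand{\USTCONN}{\mathit{USTCONN}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\lab}{\mathrm{lab}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bchi}{\boldsymbol{\chi}}

\begin{document}

\title{The small-depth complexity of undirected connectivity,\\ with and without negations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $d\ge 2$, $s$-$t$ connectivity in undirected $n$-vertex graphs has depth-$d$ circuits of size $2^{O(n^{1/(d-1)}\log^2 n)}$. This matches the $2^{\Omega(n^{1/(d-1)})}$ lower bound that the problem inherits from parity, and so settles the exponent at every depth. The best previous construction, repeated squaring, has exponent $1/\lfloor d/2\rfloor$. We also prove that this improvement requires negations: monotone depth-$d$ circuits must have size $2^{\widetilde\Omega(n^{1/(\lfloor d/2\rfloor+1)})}$. Thus repeated squaring is asymptotically optimal for monotone circuits, and negations cut its depth in half.

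The upper bound implements a round of graph contraction with a single layer of gates. The lower bound comes from a switching lemma for certificates along a random path, proved using the Park--Pham theorem. It also gives the tight monotone bound $n^{\Theta(k^{1/\lfloor d/2\rfloor})}$ for distance-$k$ connectivity, at all depths and for distances that approach $n$ as the depth grows.
\end{abstract}

\section{Introduction}\label{sec:intro}

Deciding whether two vertices of a graph are joined by a path is one of the basic problems of complexity theory. The standard way to solve it in small space or small depth is repeated squaring, the idea behind Savitch's theorem~\cite{Sav70}. Whether repeated squaring can be beaten is an old question, surveyed by Wigderson~\cite{Wig92}.

This paper studies the question for circuits of unbounded fan-in $\AND$ and $\OR$ gates. The input is the adjacency matrix of an undirected graph on $n$ vertices, two of which are named $s$ and $t$. The function $\USTCONN$ equals $1$ when some path joins $s$ to $t$, and $\STCONN(k)$ equals $1$ when some path with at most $k$ edges does. So $\USTCONN=\STCONN(n-1)$. We ask for the least size of a depth-$d$ circuit, where $d$ may grow with $n$. Throughout the paper we write
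\[
j:=\lfloor d/2\rfloor .
\]

Connectivity was among the first functions shown to lie outside $\mathsf{AC}^0$~\cite{FSS84}. The known upper and lower bounds have nevertheless remained a factor of two apart in the depth. For $\USTCONN$ the logarithm of the size is known to lie between about $n^{1/d}$ and $n^{2/d}$. Chen, Oliveira, Servedio and Tan~\cite{COST16} reached the analogous gap, $k^{1/d}$ against $k^{2/d}$, for $\STCONN(k)$. We show that for $\USTCONN$ the lower end is correct for general circuits, and the upper end is correct for monotone circuits.

\subsection{Prior results}

\noindent{\bf Upper bounds.} Let $u=\lceil k^{1/j}\rceil$. A path of length at most $k$ splits into $u$ pieces of length at most $\lceil k/u\rceil$. One $\OR$ gate can range over the endpoints of the pieces, and one $\AND$ gate can check all the pieces. Recursing $j$ times gives a monotone circuit for $\STCONN(k)$ of depth at most $d$ and size $n^{O(k^{1/j})}$. This construction is folklore and goes back to~\cite{Nep70,Sav70}. For $\USTCONN$ it gives size $2^{O(n^{1/j}\log n)}$, and we know of no better bound in the literature.

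When every vertex has at most one successor, as in a product of permutation matrices, one layer per round of recursion is enough (see~\cite{Ros24}). Reingold's theorem~\cite{Rei08} reduces $\USTCONN$ to a problem of this kind. However, the reduction enlarges the instance by a large polynomial, which costs more than it saves.

\medskip
\noindent{\bf Lower bounds.} Parity on about $n/2$ bits is a projection of $\USTCONN$, so H{\aa}stad's theorem~\cite{Has86} gives size $2^{\Omega(n^{1/(d-1)})}$. Parity says little when $k$ is small. That regime was treated by Ajtai~\cite{Ajt89}, by Beame, Impagliazzo and Pitassi~\cite{BIP98}, and by Rossman~\cite{Ros14a}. Chen et al.~\cite{COST16} proved the bound $n^{\Omega(k^{1/d}/d)}$ for $k\le n^{1/5}$, and $n^{\Omega(k^{1/5d}/d)}$ for all $k$. More recently, Rossman~\cite{Ros24} proved size--depth tradeoffs for formulas that multiply sub-permutation matrices, and Datta~\cite{Dat26} proved average-case bounds for products of permutations. None of these results improves on the parity bound at $k=n-1$.

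\medskip
\noindent{\bf Monotone circuits.} Karchmer and Wigderson~\cite{KW90} proved that monotone formulas for $\USTCONN$ have size $n^{\Omega(\log n)}$. Yao~\cite{Yao94} and Goldmann and H{\aa}stad~\cite{GH98} proved monotone depth bounds for global connectivity. At constant depth, the monotone hierarchy theorem of Klawe, Paul, Pippenger and Yannakakis~\cite{KPPY84} transfers to connectivity through series-parallel graphs, with an exponent of about $1/d$. Lifting theorems~\cite{RM99}, which can be made to preserve the number of rounds~\cite{dRNV16}, apply to layered graphs that are wider than they are long. Such graphs have $k\le\sqrt n$, where even repeated squaring has exponent only about $1/d$ in terms of $n$. We know of no earlier monotone lower bound for $\USTCONN$ whose exponent exceeds $1/(d-1)$.

\subsection{Our results}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.5}
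\begin{tabular}{|c|c|c|c|}
\hline
 & Problem & Circuits & Size at depth $d$\\ \hline
Repeated squaring & $\STCONN(k)$, all $k$ & monotone & $n^{O(k^{1/j})}$\\ \hline
\cite{FSS84,Has86} & $\USTCONN$ & general & $2^{\Omega(n^{1/(d-1)})}$\\ \hline
\cite{COST16} & $\STCONN(k)$, $k\le n^{1/5}$ & general & $n^{\Omega(k^{1/d}/d)}$\\ \hline\hline
{\bf Theorem~\ref{thm:general}} & $\USTCONN$ & general & $2^{O(n^{1/(d-1)}\log^2 n)}$\\ \hline
{\bf Theorem~\ref{thm:monotone}(a)} & $\USTCONN$ & monotone & $2^{\Omega((n/\log^2 n)^{1/(j+1)})}$\\ \hline
{\bf Theorem~\ref{thm:monotone}(b)} & $\STCONN(k)$, $k^{1+1/j}\le n^{1-\delta}$ & monotone & $n^{\Omega(\delta k^{1/j})}$\\ \hline
\end{tabular}
\caption{Earlier bounds and those of this paper. Here $j=\lfloor d/2\rfloor$.}
\end{table}

Our first theorem says that undirected connectivity on $n$ vertices is essentially no harder than the parity of $n$ bits, at any depth.

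\begin{theorem}\label{thm:general}
For every $d=d(n)\ge2$, $\USTCONN$ has depth-$d$ circuits of size $2^{O(n^{1/(d-1)}\log^2 n)}$. The output gate can be chosen to be either an $\OR$ or an $\AND$. Consequently the least size of a depth-$d$ circuit for $\USTCONN$ is $2^{\widetilde\Theta(n^{1/(d-1)})}$.
\end{theorem}

At depth $3$, for example, the size drops from $2^{\widetilde O(n)}$ to $2^{\widetilde O(\sqrt n)}$. Our second theorem says that monotone circuits cannot achieve this saving.

\begin{theorem}\label{thm:monotone}
Let $d=d(n)\ge2$ and $j=\lfloor d/2\rfloor$.
\begin{enumerate}
\item[(a)] Monotone depth-$d$ circuits for $\USTCONN$ have size $2^{\Omega((n/\log^2 n)^{1/(j+1)})}$.
\item[(b)] Fix $\delta\in(0,1)$. If $k\ge2$ and $k^{1+1/j}\le n^{1-\delta}$, then for large $n$, monotone depth-$d$ circuits for $\STCONN(k)$ have size $n^{\Omega(\delta k^{1/j})}$.
\end{enumerate}
\end{theorem}

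The hidden constants in both theorems are absolute. Part (b) matches repeated squaring up to the constant in the exponent, with no loss in $d$. Part (a) matches it up to two layers and logarithmic factors in the exponent. It separates monotone from general circuits for $\USTCONN$ exponentially at every fixed depth $d\ge5$. When the depth grows, the two theorems give the exact value of negations.

\begin{corollary}\label{cor:half}
Let $\beta=\beta(n)$ satisfy $(\log n)^{\omega(1)}\le\beta\le n^{o(1)}$. The least depth of a circuit of size at most $2^\beta$ for $\USTCONN$ is
\[
(1+o(1))\,\frac{\log n}{\log\beta}\quad\text{for general circuits, and}\quad
(2+o(1))\,\frac{\log n}{\log\beta}\quad\text{for monotone circuits.}
\]
\end{corollary}

Theorem~\ref{thm:general} also limits the method of~\cite{COST16}. Each hard instance there either has an $s$-$t$ path of length at most $k$ or has no $s$-$t$ path at all. A circuit for $\USTCONN$ solves all such instances. Hence no argument based on such instances can match repeated squaring once $k\ge n^{j/(d-1)+\Omega(1)}$. For large $d$ this threshold is close to $\sqrt n$.

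We leave two cases open. Theorem~\ref{thm:general} does not extend to directed graphs or to exact distances, so it does not improve Savitch's theorem. Nor do we improve the lower bound of~\cite{COST16} for general circuits when $k$ is small.

\subsection{Our approach}

The circuits of Theorem~\ref{thm:general} contract the graph in rounds. In each round every cluster of vertices explores a few nearby clusters and merges into a sampled ``landmark.'' This scheme is due to Nisan, Szemer\'edi and Wigderson~\cite{NSW92}, and landmarks also appear in the work of Broder, Karlin, Raghavan and Upfal~\cite{BKRU94}. Our contribution is an implementation that spends one layer of gates on each round. This includes the cost of finding the edges between clusters.

Theorem~\ref{thm:monotone} uses the test inputs of~\cite{KW90}. A \emph{$k$-path} is a graph whose edges form a simple $s$-$t$ path of length exactly $k$. Given a coloring $\chi$ of the vertices by $\{0,1\}$ with $\chi(s)=0$ and $\chi(t)=1$, the \emph{cut graph} $K_\chi$ joins every two vertices of the same color. We prove the following.

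\begin{theorem}\label{thm:technical}
There is an absolute constant $C_0$ with the following property. Let $j\ge1$, $m\ge3$ and $k>m^j$ be integers, and suppose that
\[
\lambda:=\frac{n}{C_0\,k\,m\log^2 n}\ \ge\ 1 .
\]
Then every monotone circuit of depth at most $2j+1$ that accepts all $k$-paths and rejects all cut graphs has size at least $\lambda^m/2$.
\end{theorem}

The important feature is that $n$ has to exceed $k$ by only one factor of $\widetilde O(m)$, whatever the depth. A proof by restrictions or projections gives up part of the instance at each layer. Here the instance never shrinks.

The proof follows Razborov's method of approximations~\cite{Raz85}, which was applied to connectivity in~\cite{Yao94,GH98}. The tree-growing argument in our switching lemma is in the style of~\cite{Has86,BU99}. Approximations based on robust sunflowers were developed in~\cite{Ros14b,CKR22}. In their place we use the theorem of Park and Pham~\cite{PP24}, which grew out of the work of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ21}.

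\section{One layer or two, and outlines of the proofs}\label{sec:outline}

\noindent{\bf Why repeated squaring uses two layers.} A round of repeated squaring is an $\OR$ of $\AND$s of statements ``$u$ is near $v$.'' These statements are computed by $\OR$ gates, so they do not merge with the $\AND$ above them. For parity the situation is different. Each intermediate result has exactly one correct value. So a statement about it can be written either as an $\OR$ over the cases that make it true, or as an $\AND$ over the cases that make it false. Choosing the second form saves a layer.

\medskip
\noindent{\bf What undirected graphs allow.} The cluster that contains a given vertex also has exactly one correct value. A search among clusters does ask existential questions, of the form ``does some edge leave this set of clusters?'' But a positive answer is certified by naming one edge. A negative answer is a conjunction, over all pairs of vertices, of conditions that each involve only two clusters. Both kinds of answer therefore merge into the $\AND$ gate that checks the search. The negative answers are where negations are used.

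\subsection{Proof outline of Theorem~\ref{thm:technical}}

We attach to each gate a DNF of width less than $m$ whose variables are the colors of the vertices. These DNFs meet two requirements.
\begin{itemize}
\item {\bf They are sound on cuts.} For almost every coloring $\chi$, if the DNF of a gate accepts $\chi$, then the gate accepts $K_\chi$.
\item {\bf They have local certificates on paths.} For most $k$-paths, every gate that accepts the path has a certificate. This consists of a few vertices of the path, arranged in groups of small diameter. Every coloring that makes each group monochromatic satisfies the DNF of the gate.
\end{itemize}
An $\OR$ gate inherits a certificate from one of its children. The switching lemma shows that an $\AND$ gate multiplies the diameter by at most $m$. After $j$ layers of $\AND$ gates no group can contain both $s$ and $t$, and this leads to a contradiction.

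\subsection{Preliminaries}

Circuits consist of $\AND$ and $\OR$ gates of unbounded fan-in, and their inputs are literals. A circuit is \emph{monotone} if it has no negated inputs. \emph{Size} is the number of gates, with inputs counted as gates. \emph{Depth} is the largest number of $\AND$ and $\OR$ gates on a directed path, and ``depth $d$'' means depth at most $d$. Logarithms are to base $2$. The symbols $\widetilde O,\widetilde\Omega,\widetilde\Theta$ hide factors polylogarithmic in $n$.

The vertex set is $V$, with $|V|=n\ge4$, and $U:=V\setminus\{s,t\}$. The variable $x_{uv}=x_{vu}$ indicates the edge $\{u,v\}$. Boldface letters denote random objects.

We rely on two published theorems.

\begin{fact}[H{\aa}stad~\cite{Has86}]\label{fact:hastad}
For $d\ge2$, depth-$d$ circuits for the parity of $r$ bits have size $2^{\Omega(r^{1/(d-1)})}$, with an absolute hidden constant.
\end{fact}

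\begin{fact}[Park and Pham~\cite{PP24}]\label{fact:pp}
There is an absolute constant $K\ge1$ with the following property. Let $\mathcal H$ be a family of subsets of a finite set $X$, each of size at most $M$, where $M\ge2$. Let $\gamma>0$ satisfy $p:=K\gamma\log M\le1$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a family $\cG$ with $\sum_{A\in\cG}\gamma^{|A|}\le1/2$ such that every member of $\mathcal H$ contains a member of $\cG$.
\item[(ii)] The random set $\mathbf X_p$, which includes each element of $X$ independently with probability $p$, contains a member of $\mathcal H$ with probability at least $1/2$.
\end{enumerate}
\end{fact}

\section{From paths and cuts to the monotone bounds}\label{sec:reduction}

In this section we derive Theorem~\ref{thm:monotone} from Theorem~\ref{thm:technical}, and then derive Corollary~\ref{cor:half}. A circuit for $\USTCONN$ or for $\STCONN(k)$ accepts every $k$-path and rejects every cut graph. Also $d\le2j+1$. So Theorem~\ref{thm:technical} applies to both functions.

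\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
For part (a), set
\[
m=\Big\lfloor\big(n/(4C_0\log^2n)\big)^{1/(j+1)}\Big\rfloor,\qquad k=m^j+1 .
\]
If $m<3$, the claimed bound is $2^{O(1)}$ and there is nothing to prove. Otherwise $km\le2m^{j+1}$, so $\lambda\ge2$. The size is then at least $2^{m-1}$.

For part (b), set $m=\lceil k^{1/j}\rceil-1$, so that $m^j<k$. If $m<3$ then $k^{1/j}\le3$, and the bound holds because the function depends on at least $n-1$ variables. Otherwise $m\ge\frac23k^{1/j}$ and $km\le n^{1-\delta}$. For large $n$ this gives $\lambda\ge n^{\delta/2}$, so the size is at least $\frac12n^{\delta k^{1/j}/3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
By assumption $\log n/\log\beta\to\infty$ and $\log\log n=o(\log\beta)$.

By Theorem~\ref{thm:general}, depth $d$ suffices for general circuits once $n^{1/(d-1)}\le\beta/O(\log^2n)$. By the lower bound in its proof, depth $d$ suffices only if $n^{1/(d-1)}=O(\beta)$. Both thresholds lie at $d=(1+o(1))\log n/\log\beta$.

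For monotone circuits, repeated squaring works once $n^{1/j}\le\beta/O(\log n)$. Theorem~\ref{thm:monotone}(a) requires $(n/\log^2n)^{1/(j+1)}=O(\beta)$. Both thresholds lie at $j=(1+o(1))\log n/\log\beta$.
\end{proof}

\section{The contraction hierarchy}\label{sec:upper}

This section proves Theorem~\ref{thm:general}. We may assume that $d\le n$, since a larger depth does not change the claimed bound. Put
\[
h=d-2,\qquad q=\big\lceil n^{1/(d-1)}\big\rceil,\qquad \ell=\big\lceil q\ln(4n^2)\big\rceil .
\]
A \emph{pair} is an ordered pair of distinct vertices. Pairs are ordered lexicographically.

\subsection{Labels}

A \emph{hierarchy} is a chain of sets $V=L_0\supseteq L_1\supseteq\dots\supseteq L_h\supseteq\{s,t\}$. For a hierarchy and an input graph $G$ we define maps $\lab_i:V\to L_i\cup\{\bot\}$, starting from $\lab_0(v)=v$.

Let $1\le i\le h$. A pair $(u,w)$ \emph{leaves} a set $A\subseteq L_{i-1}$ if
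\[
x_{uw}=1,\qquad\lab_{i-1}(u)\in A,\qquad\lab_{i-1}(w)\in L_{i-1}\setminus A .
\]
For $a\in L_{i-1}$, the following procedure lists distinct members $a_1,a_2,\dots$ of $L_{i-1}$. We write $A_y=\{a_1,\dots,a_y\}$.

\medskip
\noindent$\Search_i(a)$:
\begin{enumerate}
\item Set $a_1=a$ and $y=1$.
\item If $y=\ell$, or if no pair leaves $A_y$, stop.
\item Let $e_y=(u,w)$ be the first pair that leaves $A_y$. Set $a_{y+1}=\lab_{i-1}(w)$, increase $y$ by one, and return to step 2.
\end{enumerate}
If $\lab_{i-1}(v)\ne\bot$ and $\Search_i(\lab_{i-1}(v))$ lists a member of $L_i$, let $\lab_i(v)$ be the first such member. In all other cases let $\lab_i(v)=\bot$.

\begin{definition}
A hierarchy is \emph{small} if $|L_h|\le4q+2$. It is \emph{good for $G$} if it is small and, for all $1\le i\le h$ and $a\in L_{i-1}$, the procedure $\Search_i(a)$ either lists fewer than $\ell$ vertices or lists a member of $L_i$.
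\end{definition}

\begin{lemma}\label{lem:labels}
For every hierarchy, every graph $G$ and every $0\le i\le h$:
\begin{enumerate}
\item[(a)] $\lab_i(z)=z$ for all $z\in L_i$.
\item[(b)] If $\lab_i(v)\ne\bot$, then $\lab_i(v)$ lies in the connected component of $v$.
\item[(c)] If the hierarchy is good for $G$ and the component of $v$ meets $L_i$, then $\lab_i(v)\ne\bot$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being clear. For (a), we have $\lab_{i-1}(z)=z$, and the search from $z$ lists $z$ first. For (b), the induction hypothesis shows that if $(u,w)$ leaves $A_y$, then $\lab_{i-1}(w)$ is connected to a member of $A_y$. So a search never leaves the component in which it starts.

For (c), let $Q$ be the component of $v$ and let $z\in Q\cap L_i$. Since $z\in L_{i-1}$, no vertex of $Q$ has $\lab_{i-1}$ equal to $\bot$. Let $A$ be the set listed by the search from $\lab_{i-1}(v)$. If $|A|=\ell$, then $A$ meets $L_i$ because the hierarchy is good. Otherwise no pair leaves $A$. Then the set $\{u\in Q:\lab_{i-1}(u)\in A\}$ contains $v$ and is closed under adjacency, so it equals $Q$. Hence $z=\lab_{i-1}(z)\in A$.
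\end{proof}

\begin{lemma}\label{lem:family}
There is a family of at most $n^2$ small hierarchies that contains a good hierarchy for every graph.
\end{lemma}

\begin{proof}
Form $\mathbf L_i$ from $\mathbf L_{i-1}$ by keeping $s$ and $t$, and keeping each other vertex independently with probability $1/q$. Fix $G$. The searches in round $i$ are determined by $\mathbf L_0,\dots,\mathbf L_{i-1}$. So a search that lists $\ell$ vertices misses $\mathbf L_i$ with probability at most $e^{-\ell/q}\le1/(4n^2)$. There are at most $hn\le n^2$ searches, so with probability at least $3/4$ none of them does this.

The expected size of $\mathbf L_h\cap U$ is at most $nq^{-(d-2)}\le q$. By Markov's inequality the hierarchy is small with probability at least $3/4$. It is therefore good for $G$ with probability at least $1/2$.

Now take $n^2$ independent hierarchies. They all fail for $G$ with probability at most $2^{-n^2}$, and there are fewer than $2^{n^2}$ graphs. So some choice works for all graphs. Discard the hierarchies that are not small.
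\end{proof}

\subsection{One layer per round}

Fix a hierarchy. An \emph{$i$-test} is a condition on the input graph that, for some fixed pair $(u,w)$, depends only on the three values $x_{uw}$, $\lab_i(u)$ and $\lab_i(w)$.

\begin{lemma}\label{lem:tests}
There is a multi-output circuit of depth $h$ and size $n^{O(\ell)}$ such that every $h$-test is the conjunction of some set of its outputs.
\end{lemma}

\begin{proof}
For $i\ge1$, an \emph{$i$-record} is either the symbol $\bot$ or a sequence
\[
\tau=(a_1,e_1,a_2,\dots,e_{y-1},a_y),\qquad1\le y\le\ell,
\]
where the $a_z$ are distinct members of $L_{i-1}$ and the $e_z$ are pairs. There are at most $n^{3\ell}$ such records. The \emph{true $i$-record of $v$} is $\bot$ if $\lab_{i-1}(v)=\bot$. Otherwise it is the sequence produced by $\Search_i(\lab_{i-1}(v))$. For $i=0$ there is a single record, which is the true record of every vertex. For each $v$ and $i$, every graph has exactly one true $i$-record of $v$, and that record determines $\lab_i(v)$.

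For $i\ge1$, the sequence $\tau$ above is the true $i$-record of $v$ if and only if:
\begin{itemize}
\item $\lab_{i-1}(v)=a_1$;
\item for each $z<y$, the pair $e_z$ leaves $A_z$, and $\lab_{i-1}$ of its second vertex is $a_{z+1}$;
\item for each $z<y$ and each pair $e$ that precedes $e_z$, the pair $e$ does not leave $A_z$;
\item if $y<\ell$, then for each pair $e$, the pair $e$ does not leave $A_y$.
\end{itemize}
The sets $A_z$ are fixed by $\tau$, so this is a conjunction of $(i-1)$-tests. The statement that the true record is $\bot$ is itself an $(i-1)$-test.

An \emph{$i$-clause} is specified by a pair $(u,w)$, two $i$-records $\tau,\tau'$ and a bit $b$. It is the statement
\[
(\tau\text{ is not the true $i$-record of }u)\ \vee\ (\tau'\text{ is not the true $i$-record of }w)\ \vee\ (x_{uw}\ne b).
\]
Every $i$-test is a conjunction of $i$-clauses: take one clause for each triple $(\tau,\tau',b)$ on which the test fails. Hence, for $i\ge1$, the statement that $\tau$ is the true $i$-record of $u$ is a conjunction of $(i-1)$-clauses.

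It follows that an $i$-clause is a single $\OR$ gate applied to one literal and to negations of $(i-1)$-clauses. Its negation is a single $\AND$ gate applied to one literal and to $(i-1)$-clauses. A $0$-clause is just a literal. So we use one gate for each $i$-clause and one for its negation, for $1\le i\le h$. This gives depth $h$ and at most $4hn^{6\ell+2}$ gates besides the inputs. The outputs are the $h$-clauses.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:general}}

For a small hierarchy we define two kinds of witness.
\begin{itemize}
\item A \emph{path witness} consists of distinct vertices $s=c_0,c_1,\dots,c_r=t$ of $L_h$ and pairs $(u_y,w_y)$ for $1\le y\le r$. It is \emph{valid} if for every $y$ we have $x_{u_yw_y}=1$, $\lab_h(u_y)=c_{y-1}$ and $\lab_h(w_y)=c_y$.
\item A \emph{cut witness} is a set $R\subseteq L_h$ with $s\in R$ and $t\notin R$. It is \emph{valid} if no pair $(u,w)$ has $x_{uw}=1$, $\lab_h(u)\in R$ and $\lab_h(w)\notin R$. The last condition includes the case $\lab_h(w)=\bot$.
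\end{itemize}
There are $n^{O(q)}$ witnesses, and the validity of each one is a conjunction of $h$-tests.

Witnesses are sound for every small hierarchy, whether or not it is good. By Lemma~\ref{lem:labels}(b), a valid path witness shows that each $c_{y-1}$ is connected to $c_y$. For a valid cut witness, no edge joins the set $\{v:\lab_h(v)\in R\}$ to its complement. By Lemma~\ref{lem:labels}(a), this set contains $s$ and not $t$.

Witnesses are complete when the hierarchy is good for $G$. Let $Q$ be the component of $s$. By Lemma~\ref{lem:labels}(b) and (c), a vertex $v$ lies in $Q$ if and only if $\lab_h(v)\in Q\cap L_h$. If $t\notin Q$, then $R=Q\cap L_h$ is a valid cut witness. If $t\in Q$, the labels along an $s$-$t$ path form a walk in $L_h$ from $s$ to $t$. Erasing the loops of this walk gives a valid path witness.

Thus $\USTCONN$ is the $\OR$, over the hierarchies of Lemma~\ref{lem:family} and their path witnesses, of the statement that the witness is valid. By Lemma~\ref{lem:tests}, each such statement is one $\AND$ gate on top of a circuit of depth $h$. The total depth is $h+2=d$, and the size is
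\[
n^2\big(n^{O(\ell)}+n^{O(q)}\big)=2^{O(n^{1/(d-1)}\log^2n)} .
\]
Cut witnesses give a circuit of the same shape for the negation of $\USTCONN$. By De Morgan's laws, this yields a circuit for $\USTCONN$ with an $\AND$ at the output.

The matching lower bound is the standard reduction from parity. Let $r=\lfloor n/2\rfloor-1$, and use the vertices $(i,b)$ for $0\le i\le r$ and $b\in\{0,1\}$. Given bits $z_1,\dots,z_r$, join $(i-1,b)$ to $(i,b\oplus z_i)$. Each edge variable is then a literal or the constant $0$. The vertices $s=(0,0)$ and $t=(r,1)$ are connected exactly when $z$ has odd parity. Fact~\ref{fact:hastad} now gives size $2^{\Omega(n^{1/(d-1)})}$.\qed

\begin{remark}
The same upper bound holds, with no added depth, for deciding whether the whole graph is connected: merge the output $\AND$ gates over all choices of $t$. It also holds for bipartiteness, which says that the two copies of each vertex are disconnected in the bipartite double cover. Finally, an undirected switching network with $r$ contacts is a projection of $\USTCONN$ on $O(r)$ vertices. So every such network has depth-$d$ circuits of size $2^{\widetilde O(r^{1/(d-1)})}$.
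\end{remark}

\section{Certificate Switching Lemma}\label{sec:switching}

In this section and the next we fix $n,k,m,j$ as in Theorem~\ref{thm:technical}, together with a monotone circuit. We take $C_0=8K$, where $K$ is the constant of Fact~\ref{fact:pp}, and we set
\[
r=\lceil3m\log n\rceil,\qquad\varepsilon=2^{-r},\qquad\kappa=C_0\,m\log^2n .
\]
Then $\lambda=n/(\kappa k)$. The hypothesis $\lambda\ge1$ implies $m<k\le n/2$. Also $\kappa\ge2Kr\log(m-1)$.

\subsection{Approximators}

All colorings, whether total or partial, are understood to give $s$ the color $0$ and $t$ the color $1$. Let $\bchi$ be a uniformly random coloring of $U$. A \emph{term} is a coloring $\sigma:W\to\{0,1\}$ of a set $W\subseteq U$ with $|W|\le m-1$. Two terms are \emph{compatible} if they agree wherever both are defined.

We now assign to every gate $g$ a family $\cT_g$ of terms. We write $\widetilde g(\chi)=1$ if $\chi$ extends some member of $\cT_g$, and $\widetilde g(\chi)=0$ otherwise. A term $\sigma$ \emph{forces} $g$ if
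\[
\Pr\big[\,\widetilde g(\bchi)=0\ \big|\ \bchi\text{ extends }\sigma\,\big]\le\varepsilon .
\]

\begin{definition}
The families $\cT_g$ are defined from the inputs upward.
\begin{itemize}
\item If $g$ is the input $x_{uv}$, then $\cT_g$ consists of the colorings of $\{u,v\}\cap U$ under which $u$ and $v$ have the same color.
\item If $g$ is an $\OR$ gate, then $\cT_g$ is the union of the families of its children.
\item If $g$ is an $\AND$ gate, then $\cT_g$ consists of all terms that force every child of $g$.
\end{itemize}
\end{definition}

When a term does not force a gate, the terms compatible with it have a sparse cover.

\begin{lemma}\label{lem:cover}
Suppose that a term $\sigma$ with domain $W$ does not force a gate $f$. Then there is a family $\cG(f,\sigma)$ of nonempty subsets of $U\setminus W$ with
\[
\sum_{A\in\cG(f,\sigma)}\kappa^{-|A|}\le\frac12
\]
such that the domain of every $\tau\in\cT_f$ compatible with $\sigma$ contains a member of $\cG(f,\sigma)$.
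\end{lemma}

\begin{proof}
Let $X=(U\setminus W)\times\{0,1\}$. For each $\tau\in\cT_f$ compatible with $\sigma$, form the set of all $(v,\tau(v))$ with $v$ in the domain of $\tau$ and $v\notin W$. Let $\mathcal H$ be the family of these sets. Apply Fact~\ref{fact:pp} with $M=m-1$ and $\gamma=1/(2Kr\log M)$, so that $p=1/(2r)$.

Suppose that alternative (ii) holds. The union of $r$ independent copies of $\mathbf X_p$ includes each element independently with probability at most $1/2$. Hence $\mathbf X_{1/2}$ contains a member of $\mathcal H$ with probability at least $1-2^{-r}$.

We now modify $\mathbf X_{1/2}$ one vertex $v$ at a time. Instead of including $(v,0)$ and $(v,1)$ independently, we include exactly one of them, chosen uniformly. This does not decrease the probability of containing a member of $\mathcal H$. To see this, fix the choices at all other vertices. No member of $\mathcal H$ contains both $(v,0)$ and $(v,1)$. So the event is either constant, or says that one specified element of the two is present, or says that at least one of the two is present. In the first two cases its probability is unchanged. In the last it rises from $3/4$ to $1$.

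After all the modifications, the random set is a uniformly random coloring of $U\setminus W$. We conclude that $\sigma$ forces $f$, contrary to the hypothesis.

So alternative (i) holds. Delete from its family every set that lies in no member of $\mathcal H$. Replace each remaining set by the set of vertices that it mentions, which has the same size. Since $1/\kappa\le\gamma$, the resulting family satisfies the stated inequality. That inequality also shows that the family does not contain the empty set.
\end{proof}

\subsection{Certificates}

Let $P$ be a $k$-path. Distances and diameters below are measured along $P$.

\begin{definition}
A \emph{$D$-certificate} for a gate $g$ on $P$ consists of a set $W$ of at most $m-1$ internal vertices of $P$, together with a partition of $W\cup\{s,t\}$ into blocks of diameter at most $D$. We require that every coloring of $W$ that makes all blocks monochromatic belongs to $\cT_g$.
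\end{definition}

A $D$-certificate is also a $D'$-certificate for every $D'\ge D$. If $\{u,v\}$ is an edge of $P$, then the input $x_{uv}$ has a $1$-certificate, whose only block with more than one vertex is $\{u,v\}$. A certificate for a child of an $\OR$ gate is a certificate for the gate itself.

Call a coloring $\sigma$ of a set $W$ of internal vertices of $P$ \emph{$D$-smooth} if any two vertices of $W\cup\{s,t\}$ at distance at most $D$ have the same color.

\begin{lemma}\label{lem:hit}
Suppose that $f$ has a $D$-certificate on $P$, and that $\sigma$ is a $D$-smooth term that does not force $f$. Then all vertices of some $A\in\cG(f,\sigma)$ lie on $P$.
\end{lemma}

\begin{proof}
Let $W$ be the domain of $\sigma$, and consider a block of the certificate. Its vertices that lie in $W\cup\{s,t\}$ are within distance $D$ of each other, so they have a common color. Give that color to the whole block. If there are no such vertices, give the block color $0$. Doing this for every block produces a term $\tau\in\cT_f$ that is compatible with $\sigma$. Its domain lies on $P$, and by Lemma~\ref{lem:cover} it contains a member of $\cG(f,\sigma)$.
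\end{proof}

\subsection{Statement and proof of the switching lemma}

Let $\bP$ be a uniformly random $k$-path. Its internal vertices occupy positions $1,\dots,k-1$. Suppose that we condition on the positions of a set $W$ of internal vertices. The remaining positions are then filled uniformly from $U\setminus W$. So for every $A\subseteq U\setminus W$,
\begin{equation}\label{eq:spread}
\Pr\big[A\text{ lies on }\bP\ \big|\ \text{the positions of }W\big]\le\Big(\frac{k-1-|W|}{n-2-|W|}\Big)^{|A|}\le\Big(\frac kn\Big)^{|A|}=(\kappa\lambda)^{-|A|} .
\end{equation}
The second inequality uses $k\le n/2$.

\begin{theorem}[Certificate Switching Lemma]\label{thm:switch}
Let $g$ be an $\AND$ gate and let $D\ge1$. Let $B$ be the event that every child of $g$ has a $D$-certificate on $\bP$, but $g$ has no $mD$-certificate on $\bP$. Then $\Pr[B]\le\lambda^{-m}$.
\end{theorem}

\begin{proof}
A \emph{state} is an injective map $\pi:W\to\{1,\dots,k-1\}$, where $W\subseteq U$. A path \emph{agrees} with $\pi$ if it has each $v\in W$ at position $\pi(v)$. Note that $\pi$ alone determines which colorings of $W$ are $D$-smooth. We prove, by downward induction on $|W|$, that
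\begin{equation}\label{eq:induct}
\Pr[B\mid\bP\text{ agrees with }\pi]\le\lambda^{|W|-m} .
\end{equation}
The theorem is the case $W=\emptyset$. If $|W|\ge m$, then \eqref{eq:induct} is trivial because $\lambda\ge1$. So assume that $|W|\le m-1$.

\medskip\noindent
\emph{Case 1: every $D$-smooth coloring of $W$ forces every child of $g$.} Join two vertices of $W\cup\{s,t\}$ when they are at distance at most $D$, and take the connected components as blocks. There are at most $m+1$ vertices in all, so each block has diameter at most $mD$. A coloring that makes the blocks monochromatic is $D$-smooth. It therefore forces every child, and so belongs to $\cT_g$. Thus $g$ has an $mD$-certificate on every path that agrees with $\pi$, and the left side of \eqref{eq:induct} is $0$.

\medskip\noindent
\emph{Case 2: some $D$-smooth coloring $\sigma$ of $W$ does not force some child $f$.} Fix one such $\sigma$ and $f$, depending only on $\pi$. If $\bP$ agrees with $\pi$ and $B$ occurs, then by Lemma~\ref{lem:hit} some $A\in\cG(f,\sigma)$ lies on $\bP$.

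Take a union bound over $A$. For each $A$, condition further on the positions of its vertices. This gives a state with domain $W\cup A$, which is strictly larger than $W$. By \eqref{eq:spread} and the induction hypothesis,
\[
\Pr[B\mid\bP\text{ agrees with }\pi]\ \le\sum_{A\in\cG(f,\sigma)}(\kappa\lambda)^{-|A|}\,\lambda^{|W|+|A|-m}
\ =\ \lambda^{|W|-m}\sum_{A\in\cG(f,\sigma)}\kappa^{-|A|}\ \le\ \lambda^{|W|-m}.\qedhere
\]
\end{proof}

\begin{remark}
The proof takes no union bound over the children of $g$, or over the ways of arranging vertices into blocks. The positions revealed so far determine the next child and the next coloring to examine. This is why each new vertex costs only a factor $\kappa$, and why $k$ can be as large as $n/\kappa$.
\end{remark}

\section{Proof of Theorem~\ref{thm:technical}}\label{sec:final}

Suppose that a monotone circuit of depth at most $2j+1$ accepts all $k$-paths and rejects all cut graphs, and that its size $S$ is less than $\lambda^m/2$. In particular $S<n^m$.

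Whenever a gate feeds a gate of the same type, we may replace that wire by wires from its children. This increases neither the size nor the depth. So we assume that the gate types alternate along every path, and we define the approximators for this circuit.

\subsection{Soundness on cuts}

\begin{lemma}\label{lem:sound}
With probability at least $1-1/(2S)$ over $\bchi$, every gate $g$ satisfies $\widetilde g(\bchi)\le g(K_{\bchi})$.
\end{lemma}

\begin{proof}
Call $\chi$ \emph{typical} if $\widetilde f(\chi)=1$ whenever $f$ is a gate and $\chi$ extends a term that forces $f$. Fix $f$ and a domain $W$. The probability that the restriction of $\bchi$ to $W$ forces $f$, and yet $\widetilde f(\bchi)=0$, is at most $\varepsilon$. There are at most $n^{m-1}$ domains. So $\bchi$ fails to be typical with probability at most
\[
Sn^{m-1}\varepsilon\le Sn^{-2m-1}\le\frac1{2S}.
\]

For a typical $\chi$ we prove the inequality by induction over the circuit. It is an equality at the inputs, and it is preserved by $\OR$ gates. Let $g$ be an $\AND$ gate with $\widetilde g(\chi)=1$. Then $\chi$ extends a term that forces every child $f$ of $g$. Since $\chi$ is typical, $\widetilde f(\chi)=1$ for each such $f$. By induction $f(K_\chi)=1$ for each such $f$, and so $g(K_\chi)=1$.
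\end{proof}

\subsection{Certificates on paths}

Let $a(g)$ be the largest number of $\AND$ gates on a path from an input to $g$, counting $g$ itself.

\begin{lemma}\label{lem:cert}
With probability greater than $1/2$ over $\bP$, every gate $g$ that accepts $\bP$ has an $m^{a(g)}$-certificate on $\bP$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:switch} to each $\AND$ gate $g$, with $D=m^{a(g)-1}$. The probability that any of the resulting bad events occurs is at most $S\lambda^{-m}<1/2$. If none occurs, the claim follows by induction over the circuit. Inputs and $\OR$ gates were handled after the definition of certificates. If an $\AND$ gate $g$ accepts $\bP$, then so do all its children. They have $m^{a(g)-1}$-certificates by induction, and so $g$ has an $m^{a(g)}$-certificate.
\end{proof}

\subsection{Completing the proof}

We first find a gate $f$ that accepts every $k$-path and satisfies
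\[
a(f)\le j\qquad\text{and}\qquad\Pr[f(K_{\bchi})=0]\ge1/S .
\]
If the output is not an $\AND$ gate, let $f$ be the output. If it is an $\AND$ gate, then all its children accept every $k$-path, and each cut graph is rejected by some child. In that case let $f$ be a child that rejects the most cut graphs. In both cases $f$ is an $\OR$ gate or an input, and it has depth at most $2j+1$. Since the gate types alternate, $a(f)\le j$.

By Lemma~\ref{lem:sound},
\[
\Pr[\widetilde f(\bchi)=0]\ge\frac1S-\frac1{2S}>n^{-3m}\ge\varepsilon .
\]
So the empty term $\sigma_0$ does not force $f$. The distance from $s$ to $t$ is $k>m^j$, so $\sigma_0$ is $m^j$-smooth on every $k$-path.

By Lemma~\ref{lem:cert}, the gate $f$ has an $m^j$-certificate on $\bP$ with probability greater than $1/2$. By Lemma~\ref{lem:hit}, whenever this happens some member of $\cG(f,\sigma_0)$ lies on $\bP$. But by \eqref{eq:spread} and Lemma~\ref{lem:cover}, the probability of the latter event is at most
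\[
\sum_{A\in\cG(f,\sigma_0)}(\kappa\lambda)^{-|A|}\le\frac12 .
\]
This contradiction proves Theorem~\ref{thm:technical}.\qed

\begin{remark}
Theorem~\ref{thm:technical} is close to optimal. When $k=m^j+1$, repeated squaring with $m+1$ pieces per round has depth $2j$ and size $n^{m+O(1)}$. The lower bound is $\frac12\big(n/\widetilde O(km)\big)^m$. The factor $m$ in this denominator is the only reason that Theorem~\ref{thm:monotone}(a) has $j+1$ in place of $j$. We have not been able to remove it.
\end{remark}

\end{document}
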